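\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newcommand{\nN}{\mathbb{N}}
\newcommand{\nZ}{\mathbb{Z}}
\newcommand{\nR}{\mathbb{R}}
\newcommand{\nQ}{\mathbb{Q}}
\newcommand{\nP}{\mathbb{P}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\sHom}{\mathscr{H}om}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
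\DeclareMathOperator{\en}{end}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Fujita}{Fujita's Vanishing Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[The Error Term in Asymptotic Regularity]{The Error Term in the Asymptotic Regularity of Powers of Ideal Sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an ideal sheaf $\sI$ on $\nP^n$ with $s$-invariant $s$, Niu proved that $sp\leq\reg\sI^p\leq sp+e$. We determine the error term. First we show that $\reg\sI^p-\lceil sp\rceil$ counts the systems, in a fixed finite list of systems of linear differential equations, that have a nonzero homogeneous polynomial solution of degree $p$. Then we prove the converse for every value of the $s$-invariant, for large $p$ and up to adding a linear function. When $s$ is rational, all error terms are realized in this sense by nonsingular varieties. As a consequence, no algorithm decides whether $\reg\sI^p$ is eventually linear.
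\end{abstract}
\maketitle

\section{Introduction}
\noindent The ground field $k$ is algebraically closed of characteristic zero, and ideal sheaves are nonzero. Let $\sI$ be an ideal sheaf on $\nP^n$. Cutkosky, Ein and Lazarsfeld \cite{CEL} proved that the Castelnuovo--Mumford regularity of its powers satisfies $\lim\reg\sI^p/p=s$, where $s=s(\sI)$ is the $s$-invariant. Niu \cite[Theorem 1]{Niu1} sharpened this to
\begin{equation}\label{eq:niu}
sp\leq\reg\sI^p\leq sp+e\qquad\text{for all }p\geq1,
\end{equation}
with a constant $e$ depending on $\sI$.

What is the bounded function $\reg\sI^p-sp$? For the powers of a homogeneous ideal, the corresponding difference is eventually constant \cite{CHT}, \cite{Kod}, and Hoa, Nguyen and Trung \cite{HNT} have studied which sequences occur. For ideal sheaves, it is eventually constant if $s$ is an integer and $\sI(s)$ is globally generated \cite{Chardin}, \cite{Niu2}. Cutkosky and Kurano \cite{CK} proved eventual periodicity, under additional conditions, for points in a weighted projective plane. On the other hand, $s$ may be irrational \cite{Cut}, and \cite[Section 4]{CHT} contains a nonperiodic example in positive characteristic. The analogue of \eqref{eq:niu} for symbolic powers, conjectured in \cite{Niu1}, was recently disproved by H\`a and Trung \cite{HT}.

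We answer the question for arbitrary ideal sheaves. Call a set $S$ of positive integers a {\em degree set} if there is a system $\Theta u=0$ of linear partial differential equations with polynomial coefficients such that $p\in S$ exactly when the system has a nonzero solution whose entries are forms of degree $p$. For instance, the squares and the composite numbers are degree sets. The first part of the paper turns \eqref{eq:niu} into a formula.

\begin{introthm}\label{intro:1}
Let $\sI$ be an ideal sheaf on $\nP^n$ with $s$-invariant $s$. There are degree sets $S_1\supseteq\cdots\supseteq S_e$ such that
$$\reg\sI^p=\lceil sp\rceil+\#\{j\mid p\in S_j\}\qquad\text{for all }p\geq1.$$
\end{introthm}

The proof combines \eqref{eq:niu} with a description of the cohomology of all the $\sI^p(m)$ by harmonic representatives in the dual of a resolution of the Rees algebra.

The second part contains our main result: up to a linear function, Theorem \ref{intro:1} is the only constraint on the asymptotic regularity. This holds for every $s$-invariant, rational or not.

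\begin{introthm}\label{intro:2}
Let $s$ be the $s$-invariant of an ideal sheaf $\sJ$ on a nonsingular projective variety with respect to a very ample line bundle, and let $S_1\supseteq\cdots\supseteq S_e$ be degree sets. There are an ideal sheaf $\sI$ on some $\nP^n$ and integers $d,b$ such that
$$\reg\sI^p=\lceil sp\rceil+\#\{j\mid p\in S_j\}+dp+b\qquad\text{for }p\gg0.$$
If $\sJ$ is invertible, which can be arranged for every rational $s\geq0$, then $\sI$ can be chosen to define a nonsingular variety.
\end{introthm}

The idea is to realize a first order differential operator as a connecting homomorphism in the cohomology of a sheaf on a nonreduced scheme. We then embed that scheme as the only nontrivial fiber of a contraction of a nonsingular variety, without changing the degrees in which $H^1$ vanishes. As in \cite{CEL} and \cite{Niu1}, the basic tool is Fujita's vanishing theorem. The final passage from a divisor on a subvariety to an ideal sheaf on $\nP^n$ follows the examples of \cite{Cut} and \cite{CEL}.

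Thus there is a nonsingular variety for which $\reg\sI^p-sp$ eventually takes one value at the primes and another at the composite numbers. The negative solution of Hilbert's tenth problem gives a further consequence.

\begin{introcor}\label{intro:3}
For some $n$, there is no algorithm which decides, from the equations of an ideal sheaf $\sI$ on $\nP^n$ over $\overline{\nQ}$, whether $\reg\sI^p$ is a linear function of $p$ for $p\gg0$.
\end{introcor}

\section{Asymptotic regularity and differential equations}
\noindent This section proves Theorem \ref{intro:1}. We first fix notation, referring to \cite[Sections 1.8 and 5.4]{Laz} for background. Line bundles are often written additively, and their pull-backs are denoted by the same letters.

\begin{definition}\label{def:s}
Let $Y$ be a nonsingular projective variety of positive dimension with a very ample line bundle $G=\sO_Y(1)$. The {\em regularity} $\reg\sF$ of a coherent sheaf is the least $m$ with $H^i(Y,\sF(m-i))=0$ for all $i>0$. For an ideal sheaf $\sJ$, let $\mu:W=\Bl_{\sJ}Y\to Y$ have exceptional divisor $E$. The {\em $s$-invariant} of $\sJ$ is the least real number $s$ for which $sG-E$ is nef.
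\end{definition}

If $m\geq\reg\sF$, then the defining vanishing holds for $m$ and $\sF(m)$ is globally generated. For $p\gg0$ we have $\mu_*\sO_W(-pE)=\sJ^p$, with no higher direct images. Further, $s\geq0$, and $tG-E$ is ample for $t>s$.

As observed in \cite{CEL}, the number $s$ is algebraic. Indeed, $sG-E$ is nef and not ample. By the Nakai criterion for real divisors \cite{CP}, $s$ is a root of $(tG-E)^{\dim V}\cdot V$ for some subvariety $V\subseteq W$, and this polynomial is positive for $t>s$.

\begin{definition}
Let $R=k[t_0,\dots,t_r]$ and $\partial_i=\partial/\partial t_i$, where $r$ is arbitrary. A {\em system} is a matrix $\Theta$ over the Weyl algebra $R\langle\partial_0,\dots,\partial_r\rangle$. A {\em solution of degree $p$} is a column $u$ with entries in $R_p$ such that $\Theta u=0$. The {\em degree set} of $\Theta$ consists of the integers $p\geq1$ for which there is a nonzero solution of degree $p$.
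\end{definition}

We write $\xi_\nu$ for the operators $t_i\partial_j$, listed in some order. For a variable or a group of variables $z$, we write $\theta_z=\sum z_i\,\partial/\partial z_i$ for its Euler operator.

\begin{lemma}\label{lem:normal}
Every degree set $S$ is the degree set of a system $M+\sum_\nu M_\nu\xi_\nu$ with constant matrices $M,M_\nu$. There is also a system $\Theta$ of this form such that $S$ is the set of $p\geq1$ for which the induced map $\Theta_p:R_p^\alpha\to R_p^\beta$ is not surjective.
\end{lemma}

\begin{proof}
Grade the Weyl algebra by $\deg t_i=1$ and $\deg\partial_i=-1$. Each row of a system may be replaced by its homogeneous components. Multiply a row of degree $-\delta<0$ on the left by $t_0^\delta$. Replace a row of degree $\delta>0$ by its left multiples by all monomials of order $\delta$ in the $\partial_i$. These changes preserve the solutions of each degree.

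Now all entries have degree zero, so they are linear combinations of words in the $\xi_\nu$, of length at most $\ell$ say. For each word $w$ of length at most $\ell$, introduce a column of unknowns $u_w$, with $u_\emptyset=u$ and with equations $u_{\xi_\nu w}=\xi_\nu u_w$. The original equations become linear relations among the $u_w$ with constant coefficients. This proves the first assertion.

For the second, take the transpose with respect to the bilinear form for which the monomials are orthogonal and $\langle t^a,t^a\rangle=a!$. The transpose of $t_i\partial_j$ is $t_j\partial_i$.
\end{proof}

\begin{lemma}\label{lem:closure}
\begin{enumerate}
\item A finite union of degree sets is a degree set.
\item If $S$ is a degree set and $N\geq1$, then so is $\{p\mid Np\in S\}$.
\item Let $\Theta(p,a)$ be a system depending polynomially on parameters $p,a_1,\dots,a_\ell$. Let $\Omega\subseteq\nR^{1+\ell}$ be a semialgebraic set defined over $\nQ$, and let $c_0,\dots,c_\ell$ be positive integers. Let $S$ be the set of $p\geq1$ for which there is $a\in\nN^\ell$ such that $a_i\leq c_ip$, $(p,a)\in\Omega$, and $\Theta(p,a)$ has a nonzero solution of some degree $\leq c_0p$. Then $S$ is a degree set.
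\end{enumerate}
\end{lemma}

\begin{proof}
(1) By adding equations $\partial_iu=0$ for the unused variables, we may assume that the systems involve the same variables. Now take their direct sum.

(2) Let $V=R_1$ and $U=\Sym^NV$. The $\xi_\nu$ form a basis of $\mathfrak{gl}(V)$, which acts by derivations on the polynomial ring $\Sym U$. Regard the Veronese ideal
$$\ker\Big(\Sym U^*\to\bigoplus_p\Sym^{Np}V^*\Big)$$
as an ideal of operators with constant coefficients on $\Sym U$. The forms of degree $p$ killed by its generators make up $(\Sym^{Np}V^*)^*$, which is isomorphic to $R_{Np}$ as a $\mathfrak{gl}(V)$-module. Impose these equations on each unknown, together with the first system of Lemma \ref{lem:normal}, in which the $\xi_\nu$ now act on $\Sym U$.

(3) By (1), we may assume that the integer points of $\Omega$ are given by finitely many inequalities $P(p,a)\geq0$ with $P\in\nZ[p,a]$. In the given range we have $|P|\leq cp^h$ for some integers $c,h\geq1$. Hence $P\geq0$ if and only if $P=\sum_{i<h}a_i'p^i$ with integers $0\leq a'_i\leq cp$. Take the $a'_i$ as further parameters and add the equation $(P-\sum a'_ip^i)u=0$. This reduces us to the case where $\Omega$ is the whole space.

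Introduce new variables $z_i,z_i'$ for $0\leq i\leq\ell$. Substitute $\theta_{z_0}$ for $p$ and $\theta_{z_i}$ for $a_i$ in $\Theta$, and add the equations
$$(\theta_t+\theta_{z_0'}-c_0\theta_{z_0})u=0,\qquad(\theta_{z_i}+\theta_{z_i'}-c_i\theta_{z_0})u=0\quad(1\leq i\leq\ell).$$
If a solution is expanded in monomials in the new variables, then each term is again a solution. The terms with exponent $p$ of $z_0$ correspond exactly to the data witnessing $p\in S$, and they have total degree $Np$, where $N=1+c_0+\cdots+c_\ell$. So $NS$ is a degree set, and (2) applies.
\end{proof}

\begin{proposition}\label{prop:harmonic}
Let $\sI$ be an ideal sheaf on $\nP^n$ and let $1\leq i\leq n$. There is a system $\Theta_i(p,m)$, depending polynomially on $p$ and $m$, with the following property. For $p\geq1$ and $m\in\nZ$, its polynomial solutions all have one degree, which is an affine linear function of $(p,m)$, and they form a space of dimension $h^i(\nP^n,\sI^p(m))$.
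\end{proposition}

\begin{proof}
Choose forms $g_0,\dots,g_r\in k[x]=k[x_0,\dots,x_n]$ of the same degree $\delta$ which generate $\sI(\delta)$, and let $I=(g_0,\dots,g_r)$. The Rees algebra $\bigoplus_pI^p(\delta p)$ is a quotient of the standard bigraded ring $T=k[x,y_0,\dots,y_r]$. Let $F_\bullet$ be a finite bigraded free resolution of it, and write $F_{n-i}=\bigoplus_lT(-\alpha_l,-\beta_l)$. The part of $F_\bullet$ of degree $p$ in $y$ is a free resolution of $I^p(\delta p)$ over $k[x]$. Local duality gives
$$H^i(\nP^n,\sI^p(m))^*\cong\Ext^{n-i}_{k[x]}\big(I^p(\delta p),k[x]\big)_{\delta p-m-n-1}.$$

Identify the graded dual of $k[y]$ with $k[\eta_0,\dots,\eta_r]$, on which $y_j$ acts as $\partial/\partial\eta_j$. The dual differentials entering and leaving the term $n-i$ then become matrices $\Psi$ and $\Phi$ of differential operators in $x,\eta$, independent of $p$ and $m$. The group above is $\ker\Phi/\im\Psi$, computed on the finite dimensional space of columns $u=(u_l)$ with
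\begin{equation}\label{eq:euler}
\theta_xu_l=(\delta p-m-n-1+\alpha_l)u_l,\qquad\theta_\eta u_l=(p-\beta_l)u_l.
\end{equation}

By Artin--Schreier theory, $k=k_0(\sqrt{-1})$ for a real closed field $k_0$. We use Fischer's positive definite Hermitian form on polynomials, for which the monomials are orthogonal and a monomial with exponent $a$ has square norm $a!$. Each variable is adjoint to the corresponding derivative. So the adjoint $\Psi^*$ is again a matrix of differential operators, and it respects the bigrading. We obtain
$$\ker\Phi/\im\Psi\cong\ker\Phi\cap\ker\Psi^*.$$
Thus the equations \eqref{eq:euler} and $\Phi u=\Psi^*u=0$ have a solution space of the required dimension.

It remains to equalize the degrees of the entries. Choose $\gamma_l\in\nN$ with $\alpha_l-\beta_l+\gamma_l$ independent of $l$, and a new variable $w$. Use the unknowns $u_l'=w^{\gamma_l}u_l$. That is, impose $\theta_wu'_l=\gamma_lu_l'$ and substitute $\partial_w^{\gamma_l}u'_l/\gamma_l!$ for $u_l$.
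\end{proof}

\begin{theorem}\label{thm:necessary}
Let $\sI$ be an ideal sheaf on $\nP^n$ with $s$-invariant $s$. For $j\geq1$, the set
$$S_j=\{p\geq1\mid\reg\sI^p\geq\lceil sp\rceil+j\}$$
is a degree set, and it is empty for large $j$. Moreover $\reg\sI^p=\lceil sp\rceil+\#\{j\mid p\in S_j\}$.
\end{theorem}

\begin{proof}
The last two assertions follow from \eqref{eq:niu}. We have $p\in S_j$ if and only if
$$H^i(\nP^n,\sI^p(a+j-1-i))\neq0$$
for some $1\leq i\leq n$, where $a$ is the integer with $a-1<sp\leq a$. Since $s$ is algebraic, this condition on $(p,a)$ is semialgebraic over $\nQ$. Apply Lemma \ref{lem:closure}(3) to $\Theta_i(p,a+j-1-i)$, with $c_0$ and $c_1$ large, and take the union over $i$.
\end{proof}

\section{A realization theorem for ideal sheaves}
\noindent We now prove Theorem \ref{intro:2}. Fix $Y,G,\sJ,W,E,s$ as in Definition \ref{def:s} and degree sets $S_1\supseteq\cdots\supseteq S_e$. Put
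$$\rho(p)=\lceil sp\rceil+\#\{j\mid p\in S_j\}.$$
We use the following theorem \cite{Fuj}, \cite[Theorem 1.4.35]{Laz}. The form with a real class follows from the usual one, since $t\alpha-A$ is ample for any fixed line bundle $A$ and $t\gg0$.

\begin{Fujita}
Let $\sF$ be a coherent sheaf on a projective scheme, and let $\alpha$ be an ample real divisor class. There is $t_0$ such that $H^i(\sF\otimes N)=0$ for all $i>0$ and all line bundles $N$ for which $N-t_0\alpha$ is nef.
\end{Fujita}

We may assume that
\begin{equation}\label{eq:section}
sG-E\text{ is ample on }\mu^{-1}(Y')\text{ for some }Y'\in|G|.
\end{equation}
This is clear if $Y$ is a curve. Otherwise take $Y'$ general. By Bertini's theorems, $Y'$ is a nonsingular variety and $\mu^{-1}(Y')$ is irreducible, so its support is the blowing-up of $Y'$ along $\sJ\sO_{Y'}$. Let $s'\leq s$ be the $s$-invariant of this ideal. If $s'<s$, then \eqref{eq:section} holds. If $s'=s$, replace $Y$ by $Y'$ and repeat. This process preserves the invertibility of $\sJ$.

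\begin{definition}
A {\em model} is a projective scheme $X$ with a morphism to $Y$, an ample line bundle $H$ and a line bundle $L$, such that the class $\Lambda=L+s(H-G)$ is nef and $\Lambda+G$ is ample. We put
$$\widetilde X=X\times_YW,\qquad\Delta=\Lambda+(sG-E)=L+sH-E.$$
For a coherent sheaf $\sF$ on $\widetilde X$ we write
$$\sF(p,m)=\sF\otimes\sO\big(p(L-E)+mH\big),\qquad\en_p\sF=\sup\{m\mid H^1(\widetilde X,\sF(p,m))\neq0\}.$$
For a sheaf on $X$, these symbols refer to its pull-back to $\widetilde X$.
\end{definition}

The twist $(p,m)$ has class $p\Delta+(m-sp)H$. The variety $Y$ is a model with $H=G$ and $L=0$, and a scheme finite over a model is a model. Below, the bound implicit in ``$p\gg0$'' never depends on $m$.

\begin{lemma}\label{lem:van}
Let $X$ be a model and let $\sF$ be a coherent sheaf on $\widetilde X$.
\begin{enumerate}
\item The class $\Delta$ is nef, and $\Delta+A$ is ample for every ample class $A$ on $X$.
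\item There is $c$ such that $H^1(\sF(p,m))=0$ for $m\geq sp+c$ and $p\gg0$.
\item For every $c$, we have $H^i(\sF(p,m))=0$ for $i\geq2$, $m\geq sp-c$ and $p\gg0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The class $\Delta$ is a sum of nef classes. For $\epsilon>0$, the class $\Lambda+\epsilon G$ is ample on $X$ and $(s+\epsilon)G-E$ is ample on $W$. So $\Delta+2\epsilon G$ is ample on $\widetilde X\subseteq X\times W$, which gives (1). Part (2) follows from Fujita's theorem with $\alpha=\Delta+H$.

For (3), let $X'\subseteq\widetilde X$ be the preimage of $Y'$. By \eqref{eq:section}, the class
$$\Delta=(\Lambda+\epsilon G)+((s-\epsilon)G-E)$$
is ample on $X'$. The equation of $Y'$ gives a map $\sF\to\sF\otimes G$, whose kernel and cokernel are sheaves on $X'$. By Fujita's theorem, their twists by $G^t(p,m)$ have no higher cohomology for all $t\geq0$ and $m\geq sp-c$, once $p$ is large. Hence
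$$H^i(\sF\otimes G^t(p,m))\longrightarrow H^i(\sF\otimes G^{t+1}(p,m))$$
is injective for $i\geq2$ and all $t\geq0$. For $t=p\gg0$ these groups vanish, by Fujita's theorem with $\alpha=\Delta+G$.
\end{proof}

The next proposition converts differential equations into cohomology.

\begin{proposition}\label{prop:gadget}
There are a model $X_0$ and a coherent sheaf $\sF$ on $X_0$, both flat over $Y$, such that $\en_p\sF=\rho(p)$ for $p\gg0$.
\end{proposition}

\begin{proof}
{\em Step 1: an exact sequence on $Y$.} For any fixed $c'$ and $p\gg0$,
\begin{equation}\label{eq:nonvan}
H^1(W,\sO(p,m))\neq0\qquad\text{if }sp-c'\leq m<sp-1.
\end{equation}
Indeed, otherwise $\reg\sJ^p\leq m+1$ by Lemma \ref{lem:van}(3). Then $\sJ^p(m+1)$ is globally generated and $(m+1)G-pE$ is nef, contrary to the definition of $s$.

Put $\sU=\sO_Y(-e-2)$. For $N$ large, there is an exact sequence of vector bundles
\begin{equation}\label{eq:uvq}
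0\longrightarrow\sU\longrightarrow\sV\stackrel{\pi}{\longrightarrow}\sQ\longrightarrow0
\end{equation}
in which $\sV$ is a sum of copies of $\sO_Y(N)$. By Lemma \ref{lem:van} and \eqref{eq:nonvan}, we may fix $N$ and an integer $c>e$ so that the following hold on $W$ for $m\geq sp$ and $p\gg0$:
\begin{enumerate}
\item[(a)] $H^1(\sV(p,m))=0$ and $H^2(\sU(p,m))=0$, and hence $H^1(\sQ(p,m))=0$;
\item[(b)] $H^1(\sU(p,m))$ is nonzero if $m\leq\lceil sp\rceil+e$, and zero if $m\geq\lceil sp\rceil+c$.
\end{enumerate}

{\em Step 2: the operator.} The map $(p,m)\mapsto m+cp$ is injective on the strip $0\leq m-\lceil sp\rceil<c$. Let $S_0$ be the set of all positive integers, and put
$$\Sigma=\{m+cp\mid p\geq1,\ \lceil sp\rceil\leq m\leq\rho(p)\}=\bigcup_{j=0}^e\{\lceil sp\rceil+j+cp\mid p\in S_j\}.$$
This is a degree set by Lemma \ref{lem:closure}. Indeed, to test whether $q$ lies in the $j$-th set, use parameters $p,a\leq q$, the conditions $q=a+j+cp$, $p\geq1$ and $a-1<sp\leq a$, and a system for $S_j$ together with the equation $\theta_tu=pu$. By Lemma \ref{lem:normal} there is an operator
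$$\Theta=M+\sum_\nu M_\nu\xi_\nu:R^\alpha\longrightarrow R^\beta$$
such that, for $q\geq1$, we have $\coker\Theta_q\neq0$ if and only if $q\in\Sigma$.

{\em Step 3: a ring and a module.} Extend the $\xi_\nu$ and $\Theta$ linearly over $\sO_Y$. Let $\sA$ be the sheaf of tuples $(h,(\tau_\nu))$ with
$$h\in\sO_Y\otimes R,\qquad\tau_\nu\in\sHom(\sQ,\sV)\otimes R,\qquad\pi\tau_\nu=\xi_\nu(h)\,\mathrm{id}_{\sQ}.$$
By the Leibniz rule, $\sA$ is a commutative graded $\sO_Y$-algebra under the product
$$(h,(\tau_\nu))\cdot(h',(\tau'_\nu))=(hh',(h\tau'_\nu+h'\tau_\nu)).$$
It is a square zero extension of $\sO_Y\otimes R$ by $\bigoplus_\nu\sHom(\sQ,\sU)\otimes R$. A local splitting $\tau$ of $\pi$ gives the algebra section $h\mapsto(h,(\xi_\nu(h)\tau))$. So $\sA$ is locally isomorphic to $\sA_0\otimes R$, where $\sA_0$ is locally free of finite rank. Hence $X_0=\Proj_Y\sA$ is flat and projective over $Y$, and its reduced scheme is $Y\times\nP^r$. Put $H=G\otimes\sO_{X_0}(1)$ and $L=\sO_{X_0}(c)$. Then $\Lambda$ restricts on $Y\times\nP^r$ to $c+s$ times the hyperplane class of $\nP^r$, so $X_0$ is a model.

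Define
$$\sM=\{(v,u)\in(\sV\otimes R^\beta)\oplus(\sQ\otimes R^\alpha)\mid\pi v=\Theta u\}.$$
Since $\Theta(hu)=h\Theta u+\sum_\nu\xi_\nu(h)M_\nu u$, the formula
$$(h,(\tau_\nu))\cdot(v,u)=\Big(hv+\sum_\nu\tau_\nu M_\nu u,\ hu\Big)$$
makes $\sM$ a graded $\sA$-module. There is an exact sequence of $\sA$-modules
\begin{equation}\label{eq:M}
0\longrightarrow\sU\otimes R^\beta\longrightarrow\sM\longrightarrow\sQ\otimes R^\alpha\longrightarrow0.
\end{equation}
It shows that $\sM$ is finitely generated and that each $\sM_q$ is locally free over $\sO_Y$. So the associated sheaf $\sF$ on $X_0$ is coherent and flat over $Y$.

{\em Step 4: cohomology.} Let $m\geq sp$, $p\gg0$ and $q=m+cp$. Serre's theorem for $\widetilde X_0=\Proj_W\mu^*\sA$ gives
$$H^1(\widetilde X_0,\sF(p,m))=H^1(W,\sM_q(p,m)).$$
In degree $q$, the extension \eqref{eq:M} is obtained by tensoring \eqref{eq:uvq} with $R_q^\beta$ and pulling back along $1\otimes\Theta_q$. Its connecting homomorphism is therefore $\delta\otimes\Theta_q$, where
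$$\delta:H^0(W,\sQ(p,m))\longrightarrow H^1(W,\sU(p,m))$$
is that of \eqref{eq:uvq}. By (a), $\delta$ is surjective and $H^1(\sQ(p,m))=0$. Hence
$$H^1(\widetilde X_0,\sF(p,m))\cong H^1(W,\sU(p,m))\otimes\coker\Theta_{m+cp}.$$
By (b) and Step 2, this group is nonzero exactly when $m\leq\rho(p)$.
\end{proof}

Two standard devices, idealization and cyclic covers, allow us to replace $\sF$ by a structure sheaf and $H$ by a very ample line bundle.

\begin{lemma}\label{lem:cover}
There are a model $X$, flat over $Y$ and with $H$ very ample, and an integer $b_0\geq0$, such that $\en_p\sO_X=\rho(p)+b_0$ for $p\gg0$.
\end{lemma}

\begin{proof}
Let $X_1=\Spec_{X_0}(\sO_{X_0}\oplus\sF\otimes H^{-N})$, where the second summand has square zero. This is a model, flat over $Y$. If $N$ is large, Lemma \ref{lem:van}(2) gives
$$\en_p\sO_{X_1}=\max\{\en_p\sO_{X_0},\rho(p)+N\}=\rho(p)+N\qquad\text{for }p\gg0.$$
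Since $H$ is ample, the algebra $\Gamma=k\oplus\bigoplus_{j>0}H^0(X_1,H^j)$ has finitely many homogeneous generators $x_i$, of degrees $w_i\geq1$. Put $\Gamma'=\Gamma[z_i]/(z_i^{w_i}-x_i)$ with $\deg z_i=1$, and let $X=\Proj\Gamma'$.

The algebra $\Gamma'$ is generated over $k$ in degree one. It is free over $\Gamma$, with basis the monomials $z^a$ with $0\leq a_i<w_i$. Thus $X\to X_1$ is finite and flat, $H$ pulls back to the very ample line bundle $\sO_X(1)$, and the direct image of $\sO_X$ is $\bigoplus_aH^{-|a|}$. The lemma holds with $b_0=N+\sum(w_i-1)$.
\end{proof}

Next we pass to a nonsingular variety.

\begin{proposition}\label{prop:smooth}
There are a nonsingular projective variety $B$ of dimension at least two, a very ample line bundle $H_B$, a line bundle $L_B$ and an ideal sheaf $\fa$ on $B$ such that, with respect to $H_B$,
$$\reg(\fa^p\otimes L_B^p)=\rho(p)+b_0+2\qquad\text{for }p\gg0.$$
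If $\sJ$ is invertible, then so is $\fa$.
\end{proposition}

\begin{proof}
{\em Step 1: the variety $B$.} Take $X$ as in Lemma \ref{lem:cover}. Embed it in $P=\nP^N\times\nP^{N'}\times Y$ by means of $H$, a very ample line bundle $L+aH$, and the given morphism to $Y$. Then $H$ and $L$ extend to $P$, with $H$ globally generated. Choose a very ample line bundle $A$ on $P$ such that $X$ is cut out as a scheme by sections $f_1,\dots,f_\ell$ of $A$. Put $\ell'=\ell+\dim P$.

Let $P'=\nP(\sO_P\oplus A^{\oplus\ell'})$ be the bundle of rank one quotients, and let $D=\sO_{P'}(1)$. It has fiber coordinates $z_0\in H^0(D)$ and $z_1,\dots,z_{\ell'}\in H^0(D-A)$. Identify $P$ with the section $z_1=\cdots=z_{\ell'}=0$, on which $D$ is trivial. The system $|D|$ defines a morphism $\varphi$ which has $P$ as a scheme-theoretic fiber and is an embedding elsewhere. The class $D+\epsilon A$ is ample for $\epsilon>0$. Define $B\subset P'$ by the equations
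$$f_iz_0+\sum_{j=1}^{\ell'}g_{ij}z_j=0\qquad(1\leq i\leq\ell),$$
with general $g_{ij}\in H^0(P,2A)$. Then $B\cap P=X$ as schemes.

Away from $P$, the scheme $B$ is nonsingular of codimension $\ell$ by Bertini's theorem. The matrix $(g_{ij})$ has rank $\ell$ everywhere on $P$, because the expected codimension $\ell'-\ell+1$ of its degeneracy locus exceeds $\dim P$. So $B$ is also nonsingular of codimension $\ell$ along $X$. It is a complete intersection of ample divisors and has dimension $2\dim P$, so it is connected.

{\em Step 2: $B$ is a model.} Put $H_B=H+D$. The globally generated line bundle $H$ embeds each scheme-theoretic fiber of $\varphi|_B$, as these are $X$ and reduced points. Hence $H_B$ is very ample.

We claim that if a real class $\alpha$ on $P$ is nef on $X$, then $\alpha+\kappa D$ is nef on $B$ for $\kappa\gg0$. Choose $\kappa\geq0$ with $\alpha+\kappa A$ nef on $P$, and let $C\subset B$ be an irreducible curve. If $C\subseteq X$, then $(\alpha+\kappa D)\cdot C=\alpha\cdot C\geq0$. Otherwise some $z_j$ with $j\geq1$ is nonzero on $C$, so $D\cdot C\geq A\cdot C$. The claim follows.

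Apply the claim to $\Lambda$ and to $\Lambda+G-\epsilon A$, with $\epsilon>0$ small. Put $L_B=L+\kappa D$ for a large integer $\kappa$. The corresponding class is $\Lambda_B=\Lambda+(\kappa+s)D$. We find that $\Lambda_B-D$ is nef, and that $\Lambda_B+G$ is the sum of a nef class and $D+\epsilon A$. So $(B,H_B,L_B)$ is a model, and $\Delta-D$ is nef on $\widetilde B$. Its line bundles restrict to $H$ and $L$ on $X$.

{\em Step 3: comparison of $H^1$.} Let $\fa=\sJ\sO_B$. Since $B\to Y$ is surjective, $\fa$ is nonzero, and it is invertible if $\sJ$ is. The blowing-up $B^+=\Bl_{\fa}B$ is a closed subscheme of $\widetilde B$. By flatness, $\widetilde X$ is the blowing-up of $X$ along $\fa\sO_X$. So $\widetilde X\subseteq B^+$, and $\widetilde X$ is cut out there by $z_1,\dots,z_{\ell'}$. We show that for $m\geq sp$ and $p\gg0$,
\begin{equation}\label{eq:compare}
H^1(B^+,\sO(p,m))=0\iff H^1(\widetilde X,\sO(p,m))=0.
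\end{equation}

Put $N_t=\sO_{B^+}(t(A-D))$. The class of $N_t(p,m)$ is
$$t(\Delta+A+D)+2t(\Delta-D)+(p-3t)\Delta+(m-sp)H_B.$$
The class $\Delta+A+D$ is ample by Lemma \ref{lem:van}(1). So Fujita's theorem gives an integer $t_0\geq1$ such that $H^1(N_{t_0}(p,m))=0$ for $p\geq3t_0$ and $m\geq sp$. For $0\leq t<t_0$, consider the exact sequences
$$N_{t+1}^{\oplus\ell'}\longrightarrow N_t\longrightarrow A^t|_{\widetilde X}\longrightarrow0,\qquad H^0(P,A^t)\otimes\sO_{\widetilde X}\longrightarrow A^t|_{\widetilde X}\longrightarrow0.$$
Apply Lemma \ref{lem:van}(3) to the finitely many kernels and images involved. It shows that these sequences stay exact under the functor $H^1(-(p,m))$ for $m\geq sp$ and $p\gg0$.

The first sequence with $t=0$ gives the implication from left to right in \eqref{eq:compare}. Conversely, suppose that $H^1(\widetilde X,\sO(p,m))=0$. The second sequence gives $H^1(A^t|_{\widetilde X}(p,m))=0$ for $t<t_0$. The first then gives $H^1(N_t(p,m))=0$, by descending induction from $t=t_0$ to $t=0$. This proves \eqref{eq:compare}.

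Since $\rho(p)+b_0\geq sp$, we get $\en_p\sO_{B^+}=\rho(p)+b_0$ for $p\gg0$. For such $p$, the sheaves $\fa^p\otimes L_B^p\otimes H_B^m$ and $\sO_{B^+}(p,m)$ have the same cohomology. The proposition now follows from Lemma \ref{lem:van}(3).
\end{proof}

\begin{theorem}\label{thm:realize}
Put $b=b_0+2$. For every sufficiently large integer $d$, there is an ideal sheaf $\sI$ on a projective space such that
$$\reg\sI^p=\rho(p)+dp+b\qquad\text{for }p\gg0.$$
If $\sJ$ is invertible, then $\sI$ can be chosen to define a nonsingular variety.
\end{theorem}

\begin{proof}
Embed $B$ by $H_B$ as a proper subvariety of some $\nP^n$. Let $\sK$ be its ideal sheaf and $N^*=\sK/\sK^2$ its conormal bundle. There is a constant $C$ such that, for all $u\geq1$ and all coherent sheaves $\sF$ on $B$,
$$|\reg(\fa^u\otimes L_B^u)-su|\leq C,\qquad\reg\sK^u\leq Cu,\qquad\reg(N^*\otimes\sF)\leq\reg\sF+C.$$
The first bound comes from Proposition \ref{prop:smooth}, and the second from \eqref{eq:niu}. For the third, resolve $N^*$ to the left by finite sums of line bundles $\sO_B(-c_i)$. This resolution stays exact after tensoring with $\sF$, and only its first $\dim B$ terms affect the vanishing of higher cohomology.

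Take $d>3C$ so large that $L_B^{-1}(d)$ has a nonzero section. Then $\fa\otimes L_B(-d)$ is isomorphic to an ideal sheaf $\fb\subseteq\sO_B$. If $\fa$ is invertible, take $d$ so large that $(\fa\otimes L_B)^{-1}(d)$ is very ample, and let $\fb$ be the ideal of a general member of its linear system. Such a member is a nonsingular variety. In both cases let $\sI\subseteq\sO_{\nP^n}$ be the preimage of $\fb$.

Filter $\sI^p$ by the subsheaves $\sI^p\cap\sK^t$ for $0\leq t\leq p$. The last one is $\sK^p$, and for $t<p$ we have
$$(\sI^p\cap\sK^t)/(\sI^p\cap\sK^{t+1})=\fb^{p-t}\cdot(\sK^t/\sK^{t+1})\cong\Sym^tN^*\otimes\fb^{p-t}.$$
The equality can be checked in the completed local rings. These have the form $\widehat{\sO}_B[[y]]$, with $\sK=(y)$ and $\sI=\fb+(y)$. There $\sI^p$ consists of the series $\sum c_ay^a$ with $c_a\in\fb^{p-|a|}$ for $|a|<p$.

The bundle $\Sym^tN^*$ is a direct summand of $(N^*)^{\otimes t}$. So each piece with $1\leq t\leq p$ has regularity at most
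$$(s+d)(p-t)+Ct+C\leq(s+d)p-d+2C<(s+d)p-C\leq\reg\fb^p.$$
Hence $\reg(\sI^p\cap\sK)<\reg\fb^p$. The exact sequence $0\to\sI^p\cap\sK\to\sI^p\to\fb^p\to0$ now gives
$$\reg\sI^p=\reg\fb^p=\reg(\fa^p\otimes L_B^p)+dp,$$
and Proposition \ref{prop:smooth} finishes the proof.
\end{proof}

A rational number $s=u/v\geq0$ is the $s$-invariant of the invertible ideal $\sO_{\nP^1}(-u)$ with respect to $\sO_{\nP^1}(v)$. This completes the proof of Theorem \ref{intro:2}.

\begin{remark}
(1) The ideal $\sI$ has $s$-invariant $s+d$. Thus, up to an additive constant and finitely many values, the functions $\reg\sI^p-\lceil s(\sI)p\rceil$ are exactly the bounded integer valued functions $f$ for which all the sets $\{f\geq j\}$ are degree sets. This remains true if one prescribes the class of $s(\sI)$ modulo $\nZ$, among the classes that occur.

(2) The constant $b$ cannot be omitted. Suppose that $\reg\sI^{p_0}=sp_0$ for some $p_0$, where $s=s(\sI)$. Then $p_0(sG-E)$ is globally generated on the blowing-up, and defines a morphism $\psi$. For a fixed line bundle $N$ and $t\gg0$, the group $H^i(N\otimes\psi^*\sO(t))$ is nonzero exactly when $R^i\psi_*N\neq0$. Hence $\reg\sI^p-sp$ is eventually periodic; compare \cite{Niu2}. We do not determine the least possible $b$, $d$ or $n$.
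\end{remark}

\section{Examples of asymptotic regularity}
\noindent We close with some applications. Lemma \ref{lem:closure}(3), with $\Theta=0$, shows that for every polynomial $P$ with integer coefficients,
\begin{equation}\label{eq:dioph}
\{p\geq1\mid P(p,a_1,\dots,a_\ell)=0\text{ for some integers }0\leq a_i\leq p\}
\end{equation}
is a degree set.

\begin{example}
Taking $P=p-(a_1+2)(a_2+2)$ gives the composite numbers. So there is a nonsingular variety whose ideal sheaf satisfies, for $p\gg0$,
$$\reg\sI^p=\begin{cases}dp+b&\text{if $p$ is prime,}\\ dp+b+1&\text{if $p$ is composite.}\end{cases}$$
The powers of this ideal coincide with its symbolic powers and are integrally closed.
\end{example}

\begin{example}
Let $Y$ be the square of an elliptic curve, with fibers $F_1,F_2$ and diagonal $F_3$. Put $G=3(F_1+F_2)$ and $\sJ=\sO_Y(-3F_1-3F_3)$. Then $(tG-E)^2=18(t^2-3t+1)$. Since $Y$ is an abelian surface, $s$ is the larger root $(3+\sqrt5)/2$.

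Take for both $S_1$ and $S_2$ the set of squares. We obtain a nonsingular variety with irrational $s$-invariant $s+d$. For large $p$, the number $\reg\sI^p-(s+d)p-b$ lies in $(2,3)$ if $p$ is a square, and in $(0,1)$ otherwise. So $\reg\sI^p$ is not eventually of the form $\lfloor(s+d)p+\beta(p)\rfloor$ with $\beta$ periodic.
\end{example}

Finally we prove Corollary \ref{intro:3} in a more precise form. We use the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat}: for every recursively enumerable set $K\subseteq\nN$, there is a polynomial $Q$ with integer coefficients such that $K=\{a\in\nN\mid Q(a,x)=0\text{ for some }x\in\nN^\ell\}$.

\begin{corollary}
There is a nonsingular variety in some $\nP^n$ over $\overline{\nQ}$, with ideal sheaf $\sI$, for which the set of integers $a\geq1$ such that $p\mapsto\reg(\sI^a)^p$ is eventually linear is not recursive.
\end{corollary}

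\begin{proof}
Let $K$ be a recursively enumerable, nonrecursive set of primes, and choose $Q$ as above. Let $S$ be the set \eqref{eq:dioph} defined by the polynomial $(p-aa')^2+Q(a,x)^2$ in the unknowns $a,a',x$. By Theorem \ref{intro:2}, there is a nonsingular variety such that for large $p$ the number $\reg\sI^p-dp-b$ equals $1$ if $p\in S$, and $0$ otherwise.

Let $a$ be a prime. If $a\in K$, then all large multiples of $a$ lie in $S$, so $\reg\sI^{ap}$ is eventually linear in $p$. If $a\notin K$, then no power of $a$ lies in $S$, whereas all large multiples of $aa_0$ do, for any $a_0\in K$. In this case $\reg\sI^{ap}$ is not eventually linear. So the primes in the set of the statement are exactly the elements of $K$.
\end{proof}

Equations for $\sI^a$ can be computed from fixed equations for $\sI$, so Corollary \ref{intro:3} follows.

\end{document}
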